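\documentclass[11pt,a4paper]{article}

\title{\bf Lusin--Lipschitz regularity of the flow associated to ODEs and It\^o's SDEs with BV drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsmath,amsfonts,amsthm,esint}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Leb{\mathcal{L}}
\def\div{\textup{div}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
We study the equation
  $$d X_t=\sigma(X_t)\,d W_t+b(t,X_t)\,d t,\quad X_0=x\in\R^d,$$
where $\sigma$ is smooth and may vanish, and the drift $b$ belongs to $L^1(0,T;BV_{loc})$.
For $\sigma\equiv0$ and drifts in $W^{1,p}$ with $p>1$, Ambrosio, Lecumberry and Maniglia
\cite{ALM05} and Crippa and De Lellis \cite{CDL08} showed that the flow is Lipschitz continuous
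outside sets of arbitrarily small measure. We prove this property for BV drifts, provided that
either the divergence is absolutely continuous or the flow is nearly incompressible.
Consequently the flow is approximately differentiable almost everywhere, and its
Radon--Nikodym density is the reciprocal of its Jacobian. The result is new already for
ordinary differential equations with divergence-free drift in $W^{1,1}$.
\end{abstract}

{\bf MSC2020:} 34A36, 35Q49, 60H10

{\bf Key words:} Regular Lagrangian flow, stochastic flow, BV vector field,
approximate differentiability, quasi-invariance

\section{Introduction}

Let $d\geq2$, let $W_t$ be an $m$-dimensional Brownian motion, and let
$\sigma:\R^d\to\R^d\otimes\R^m$ be smooth and bounded together with all its derivatives. Given a
Borel vector field $b:[0,T]\times\R^d\to\R^d$, we are concerned with the It\^o SDE
  \begin{equation}\label{SDE}
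  d X_t=\sigma(X_t)\,d W_t+b(t,X_t)\,d t,\quad X_0=x\in\R^d.
  \end{equation}
The ordinary differential equation $\sigma\equiv0$ is included, and it is the main case.
When $b$ is smooth with bounded derivatives, $X_t$ is a flow of diffeomorphisms. It pushes the
Lebesgue measure $\Leb^d$ forward to an equivalent measure, whose density at $X_t(x)$ is
$1/\det\nabla X_t(x)$. One would like to know how much of this picture survives for singular $b$.

For non-degenerate additive noise, integrability of the drift is enough. Under the condition of
Krylov and R\"ockner \cite{KR05}, Fedrizzi and Flandoli \cite{FF13} constructed a flow of
homeomorphisms. Luo \cite{Luo15} proved that $\Leb^d$ is quasi-invariant under this flow, by
passing to the limit in the Jacobians of smooth approximations.

Without ellipticity one needs a derivative of $b$. Flows defined for almost every $x$ were
constructed by DiPerna and Lions \cite{DL89} for $W^{1,1}$ drifts with bounded divergence, and by
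Ambrosio \cite{A04} for BV drifts whose divergence is absolutely continuous and bounded below.
Bianchini and Bonicatto \cite{BB20} proved uniqueness for nearly incompressible BV fields, whose
divergence may be a singular measure. This settled Bressan's compactness conjecture.
Ambrosio's theory was extended to equations with smooth noise by Li and Luo \cite{LL12}.

The regularity of these flows is known in a much smaller class. For $b\in L^1(0,T;W^{1,p})$ with
$p>1$, Ambrosio, Lecumberry and Maniglia \cite{ALM05} proved that $X_t$ is Lipschitz continuous
outside sets of small measure. This is called the Lusin--Lipschitz property, and it is equivalent
to approximate differentiability almost everywhere. Crippa and De Lellis \cite{CDL08} made the
result quantitative and extended it to $\nabla b\in L\log L$. For $W^{1,1}$ and BV drifts, the flow
is known to be differentiable in measure, by the works of Le Bris and Lions \cite{LBL04} and of
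Bianchini and De Nitti \cite{BDN22}. Ambrosio and Mal\'y \cite{AM07} showed that this notion is
strictly weaker. Bonicatto and Marconi \cite{BM21} obtained the Lusin--Lipschitz property for
autonomous divergence-free BV fields in the plane, using the Hamiltonian structure. Stability or
mixing estimates at the endpoint were given in \cite{J10,N21,HS25}. To our knowledge, the
Lusin--Lipschitz property for general $W^{1,1}$ drifts, and a fortiori for BV drifts, has remained
open (see also the recent discussion in \cite{FJ26}).

In this paper we prove it, both in Ambrosio's class and in the nearly incompressible class.
We call a measurable map $X:\Omega\times\R^d\to C([0,T],\R^d)$ a \emph{generalized flow} of
\eqref{SDE} if $X_\cdot(x)$ is a strong solution for a.e.\ $x$ and, almost surely,
$(X_t)_\#\Leb^d=K_t\Leb^d$ for all $t\in[0,T]$, with
  $$\sup_{t\leq T}\|K_t\|_{L^\infty(B)}<\infty\quad\mbox{for every ball }B.$$

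\begin{theorem}\label{thm-main}
Let $b\in L^1(0,T;BV_{loc}(\R^d,\R^d))$ and let $X$ be a generalized flow of \eqref{SDE}.
Assume one of the following conditions:
\begin{itemize}
\item[\rm(A)] $\div\, b(t,\cdot)$ is absolutely continuous with respect to $\Leb^d$ for a.e.\ $t$;
\item[\rm(B)] almost surely, $\sup_{t\leq T}\|1/K_t\|_{L^\infty(B)}<\infty$ for every ball $B$.
\end{itemize}
Then almost surely, for every ball $B$ and every $\delta>0$, there are a compact set
$\Sigma\subset B$ with $\Leb^d(B\setminus\Sigma)\leq\delta$ and a constant $L<\infty$ such that
  \begin{equation}\label{bilip}
  L^{-1}|x-y|\leq|X_t(x)-X_t(y)|\leq L|x-y|\quad\mbox{for all }x,y\in\Sigma,\ t\in[0,T].
  \end{equation}
\end{theorem}

Condition (A) holds for every $W^{1,1}_{loc}$ drift. Condition (B) is a local form of Bressan's
near incompressibility \cite{B03}. The theorem restores the classical formula for the density.

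\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{thm-main}, almost surely the following holds for every
$t\in[0,T]$. The map $X_t$ is injective on a set of full measure, it is approximately
differentiable almost everywhere, and its approximate differential satisfies
  $$K_t(X_t(x))\,|\det\nabla X_t(x)|=1\quad\mbox{for a.e. }x\in\R^d.$$
\end{corollary}

Our method also gives an endpoint version of the Crippa--De Lellis estimate. We write
$b_t=b(t,\cdot)$ and $|Db_t|=\sum_{i,j}|D_jb^i_t|$.

\begin{theorem}\label{thm-quant}
Let $\sigma$ be constant, let $b\in L^1(0,T;BV_{loc}(\R^d,\R^d))$, and let $X$ be a generalized
flow with $K_t\leq\Theta$ for all $t$. Suppose that $|Db_t|\leq h(t)\Leb^d+\nu_t$ for a.e.\ $t$,
where $0\leq h\in L^1(0,T)$ and $(\nu_t)$ is a measurable family of nonnegative measures.
Then almost surely, for every ball $B$ and every $\delta>0$, the estimate \eqref{bilip} holds on a
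compact set $\Sigma\subset B$, with
  $$L=\exp\bigg(C_d+C_d\int_0^Th(t)\,d t\bigg),\qquad
  \Leb^d(B\setminus\Sigma)\leq\delta+C_d\,\Theta\int_0^T\nu_t(\R^d)\,d t.$$
The constant $C_d$ depends only on $d$.
\end{theorem}

If $\nabla b\in L^1([0,T]\times\R^d)$, we may take $h\equiv\lambda$ and
$\nu_t=(|Db_t|-\lambda\Leb^d)^+$. Thus $L$ depends only on $T$, $d$, $\Theta$, the size of the
exceptional set and the modulus of equi-integrability of $\nabla b$. For BV drifts, the constant
in Theorem \ref{thm-main} also depends on the polar of the singular part of $Db$. It cannot be
bounded by an exponential of the total variation. Such a bound would imply Bressan's mixing
conjecture \cite{B03}, which was recently disproved by Bou-Rabee and Cooperman \cite{BRC26}.
We do not know whether some other function of the total variation suffices.

Let us explain the proof. The argument of \cite{CDL08} integrates the maximal function of $Db_t$
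along trajectories. This fails at the endpoint, because weak $L^1$ bounds cannot be integrated in
time. We put the supremum outside the time integral and consider
  \begin{equation}\label{maximal}
  \sup_{r>0}\ r^{-d}\int_0^t|Db_s|\big(B(X_s(x),r)\big)\,d s.
  \end{equation}
Each trajectory is stopped when this quantity reaches a small constant. Before they are stopped,
two trajectories keep their distance up to a fixed factor. Hence the tubes around the stopped
trajectories obey a Vitali covering lemma, and the mass of these trajectories is at most a constant
times the total variation. The covering step is related to Yang's maximal function for skewed
cylinders \cite{Y22}. There the cylinders are selected by a smallness condition on the spatial
maximal function of the gradient, which the stopping time allows us to avoid.

The singular part of $Db$ is not small, so it needs further work. As in \cite{A04,HLB11}, we use
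Alberti's rank-one theorem and an anisotropic rescaling. This makes all its entries small except
one diagonal entry, which is also small under (A). Under (B) we avoid this entry by counting the
mass between two trajectories, an idea close to the cylinders of approximate flow in \cite{BB20}.
The uniqueness theorems of \cite{A04,BB20} are not used, and uniqueness of the flow follows from
our proof.

Section 2 collects facts on BV functions and removes the noise by a change of variables.
Section 3 contains the estimates on a short time interval. In Section 4 we combine them to prove
the results stated above.

\section{Notations and preliminary results}

From now on $|\cdot|$ is the maximum norm for vectors, which changes the constant in \eqref{bilip}
by a factor of at most $\sqrt d$. We write $Q(z,r)=\{y:|y-z|\leq r\}$; this cube has volume $(2r)^d$.
We split $z=(z_1,z')$ and $b=(b^1,b')$, where $z',b'\in\R^{d-1}$. For a matrix $P$ we set
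$\|P\|=\sum_{i,j}|P_{ij}|$. The symbol $\fint$ denotes an average. We fix a Borel representative of
$b$, and we may assume that $b_t\in BV_{loc}$ for every $t$.

We shall use two standard inequalities (see \cite[Chapter 3]{AFP00}).

\begin{lemma}\label{lem-BV}
Let $v\in BV_{loc}(\R^d)$.
\begin{itemize}
\item[\rm(i)] For every Borel set $S$ and every $y\in\R^d$,
  $$\int_S|v(z+y)-v(z)|\,d z\leq\sum_{j=1}^d|y_j|\int_0^1|D_jv|(S+sy)\,d s.$$
\item[\rm(ii)] If $Q\subset Q^\ast$ are cubes of radii $r$ and $r^\ast\leq3r$, then
$\big|\fint_Qv-\fint_{Q^\ast}v\big|\leq C_d\,r^{1-d}|Dv|(Q^\ast)$.
\end{itemize}
\end{lemma}

Indeed, (i) follows from the identity of measures
$v(\cdot+y)-v=\sum_jy_j\int_0^1D_jv(\cdot+sy)\,d s$, and (ii) follows from Poincar\'e's inequality.

Write $Db_t=\nabla b_t\,\Leb^d+D^sb_t$ for the Lebesgue decomposition. Let $\beta$ be the measure
$|D^sb_t|\,d t$ on $[0,T]\times\R^d$, and let $P$ be a Borel matrix field with $\|P\|=1$ and
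$D^sb_t\,d t=P\beta$. Alberti's theorem \cite{Al93}, applied for a.e.\ $t$, gives the following.

\begin{theorem}\label{thm-alberti}
The matrix $P(t,z)$ has rank one for $\beta$-a.e.\ $(t,z)$.
\end{theorem}

Under condition (A) we also have $\textup{tr}\,P=0$ $\beta$-almost everywhere.

It is convenient to work on the path space $\Gamma=C([0,T],\R^d)$. An \emph{integral curve} of $b$
is an absolutely continuous $\gamma\in\Gamma$ with $\dot\gamma(t)=b(t,\gamma(t))$ for a.e.\ $t$.
A Borel measure $\eta$ on $\Gamma$ is called \emph{regular} for $b$ if it is concentrated on
integral curves, and its image under $\gamma\mapsto\gamma(t)$ has a density $\rho_t$ which is
locally bounded, uniformly in $t\in[0,T]$. Such a measure is finite on compact sets.
A set $G\subset\Gamma$ is an \emph{$L$-bundle} on an interval $I$ if
  $$|\gamma(t)-\xi(t)|\leq L|\gamma(s)-\xi(s)|\quad\mbox{for all }\gamma,\xi\in G,\ s,t\in I.$$
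The closure of an $L$-bundle is again an $L$-bundle.

\begin{lemma}\label{lem-limit}
Let $\eta$ be regular and let $E\subset\Gamma$ be compact. Suppose that for every small $\eps>0$
there is a compact set $G_\eps\subset E$ with $\eta(E\setminus G_\eps)\leq a$ and
  $$|\gamma(t)-\xi(t)|\leq L\big(|\gamma(s)-\xi(s)|+\eps\big)\quad
  \mbox{for all }\gamma,\xi\in G_\eps,\ s,t\in I.$$
Then there is a compact $L$-bundle $G\subset E$ on $I$ with $\eta(E\setminus G)\leq a$.
\end{lemma}

\begin{proof}
We may assume that no $G_\eps$ is empty. Along some sequence $\eps_n\to0$, the sets $G_{\eps_n}$
converge in the Hausdorff distance to a compact set $G\subset E$, which is an $L$-bundle on $I$.
Every neighborhood of $G$ in $E$ contains $G_{\eps_n}$ for large $n$. Hence
$\eta(G)\geq\limsup_n\eta(G_{\eps_n})$.
\end{proof}

Finally we remove the noise, as in \cite{OP89,LL12}. Let $\phi_t$ be the flow of \eqref{SDE} with
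$b=0$. By \cite[Chapter 4]{K90}, almost surely $\phi_t$ is a smooth diffeomorphism for all $t$, and
$\phi_t$, $\phi_t^{-1}$ and their spatial derivatives are jointly continuous. Set
  $$Y_t(x)=\phi_t^{-1}(X_t(x)),\qquad\tilde b(t,y)=[\nabla\phi_t(y)]^{-1}b(t,\phi_t(y)).$$

\begin{proposition}\label{prop-transform}
Let $b\in L^1(0,T;BV_{loc})$ and let $X$ be a generalized flow. Almost surely,
$\tilde b\in L^1(0,T;BV_{loc})$ and the image $\eta$ of $\Leb^d$ under $x\mapsto Y_\cdot(x)$ is
regular for $\tilde b$. If {\rm(A)} holds for $b$, then it holds for $\tilde b$. If {\rm(B)} holds,
then $1/\rho_t$ is locally bounded, uniformly in $t$.
\end{proposition}

\begin{proof}
For a.e.\ $x$, the generalized It\^o formula \cite[Section 3.3]{K90} gives
  $$d Y_t=\nabla\phi_t^{-1}(X_t)\,b(t,X_t)\,d t=\tilde b(t,Y_t)\,d t.$$
By Fubini's theorem, almost surely $Y_\cdot(x)$ is an integral curve of $\tilde b$ for a.e.\ $x$.
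The class $L^1(0,T;BV_{loc})$ is preserved by composition with $\phi_t$ and by multiplication with
$[\nabla\phi_t]^{-1}$. Put $J_t=\det\nabla\phi_t>0$. The change of variables formula gives
  $$\rho_t=J_t\,K_t\circ\phi_t,\qquad\div(J_t\tilde b_t)=(\phi_t^{-1})_\#(\div\,b_t),$$
and the remaining assertions follow.
\end{proof}

\section{Estimates on a short time interval}

This section is deterministic. Let $b\in L^1(0,T;BV_{loc})$ and let $\eta$ be regular for $b$.
We fix an interval $I=[t_0,t_1]\subset[0,T]$ and a bounded Borel set $U$ such that
  $$\rho_t\leq1\quad\mbox{a.e. on }U,\mbox{ for every }t\in I.$$
We treat two cases in parallel. In each of them we define measures $\mu_t$, a constant $L_0$ and,
for every scale $r>0$, a radius $w$ and a function $f_r$.

\medskip
\noindent{\bf Case I.} There is no further assumption. We put $\mu_t=|Db_t|$, $L_0=3$, $w=r$ and
  $$f_r(t,z)=\frac1w\fint_{|y|\leq w}|b(t,z+y)-b(t,z)|\,d y.$$

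\noindent{\bf Case II.} We assume that $\rho_t\geq\kappa$ a.e.\ on $U$ for every $t\in I$, where
$\kappa\in(0,1]$. We put
  $$\mu_t=\sum_{(i,j)\neq(1,1)}|D_jb_t^i|,\qquad M=\frac{2^{d+1}}\kappa,\qquad
  L_0=12M,\qquad w=2Mr,$$
and $f_r=\frac12(g_r+\tilde g_r)$, where
  \begin{align*}
  g_r(t,z)&=\frac1w\fint_{|y|\leq w}|b'(t,z+y)-b'(t,z)|\,d y,\\
  \tilde g_r(t,z)&=\frac1w\fint_{|y'|\leq w}|b^1(t,z_1,z'+y')-b^1(t,z)|\,d y'.
  \end{align*}
The point of Case II is that $D_1b^1$ does not appear in $\mu_t$.

\medskip
In both cases $w\leq L_0r$, and Lemma \ref{lem-BV}(i) gives, for every Borel set $S$,
  \begin{equation}\label{f-mu}
  \int_Sf_r(t,z)\,d z\leq\sup_{|y|\leq w}\mu_t(S+y).
  \end{equation}

We first show that, in Case II, two curves along which $f_r$ is small cannot separate at the scale
$r$. Otherwise there would not be enough mass to fill the space between them.

\begin{lemma}[Estimate at one scale]\label{lem-one}
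In Case II, let $c_0=(4M)^{-d}(4M+4)^{-1}$. For every $r>0$ there is an $\eta$-null set $N_r$ with
the following property. Let $p,q\in\Gamma\setminus N_r$, let $J\subset I$ be a compact interval,
and let $s\in J$. Assume that $Q(p(t),Mr)\subset U$ for $t\in J$, and that
  $$|p(s)-q(s)|\leq r,\qquad\int_Jf_r(t,p(t))\,d t\leq c_0,\qquad\int_Jf_r(t,q(t))\,d t\leq c_0.$$
Then $|p(t)-q(t)|<Mr$ for all $t\in J$.
\end{lemma}

\begin{proof}
For $\alpha>0$ let $H_\alpha=\{y:|y_1|\leq\alpha,\ |y'|\leq w\}$ and
  $$\tilde g_r^\alpha(t,z)=\frac1w\fint_{H_\alpha}|b^1(t,z+y)-b^1(t,z)|\,d y.$$
By continuity of translations, $\tilde g_r^\alpha\to\tilde g_r$ in $L^1(I\times U)$ as $\alpha\to0$.
Since $\rho_t\leq1$ on $U$, there is a sequence $\alpha_n\to0$ such that, for $\eta$-a.e.\ $\gamma$,
  \begin{equation}\label{trace}
  \lim_{n\to\infty}\int_I{\bf1}_U(\gamma(t))\,
  |\tilde g_r^{\alpha_n}-\tilde g_r|(t,\gamma(t))\,d t=0.
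  \end{equation}
Let $N_r$ be a null set outside which every curve is an integral curve satisfying \eqref{trace}.

Suppose that the conclusion fails. After shrinking $J$, we may assume that its endpoints are $s$
and $t^\ast$, that $|p-q|\leq Mr$ on $J$, and that equality holds at $t^\ast$. In particular
$p(t),q(t)\in U$ for $t\in J$. We omit the time variable when no confusion can arise.

The cube $Q(p,Mr)$ is contained in both $Q(p,w)$ and $Q(q,w)$. Averaging over it gives
  $$|b'(p)-b'(q)|\leq2^dw\big(g_r(p)+g_r(q)\big).$$
The integral over $J$ of the right hand side is at most $2^{d+3}Mc_0r\leq r$. Therefore
  \begin{equation}\label{transversal}
  |p'-q'|\leq2r\ \mbox{ on }J,\qquad|p_1(t^\ast)-q_1(t^\ast)|=Mr.
  \end{equation}
For $t\in J$, consider the cylinder
  $$V_t=\big\{z:z_1\mbox{ is strictly between }p_1(t)\mbox{ and }q_1(t),\ |z'-p'(t)|<2r\big\}.$$
It is contained in $Q(p(t),Mr)\subset U$. Let $Z$ be the set of integral curves $\zeta$ with
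$\zeta(t^\ast)\in V_{t^\ast}$ and $|\zeta'(t^\ast)-p'(t^\ast)|\leq r$. The lower bound on the
density yields
  \begin{equation}\label{mass}
  \eta(Z)\geq\kappa Mr(2r)^{d-1}=4^dr^d.
  \end{equation}

The curves with $\zeta(s)\in V_s$ have mass at most $\Leb^d(V_s)\leq4^{d-1}r^d$. Any other curve of
$Z$, followed from $t^\ast$ towards $s$, has a first time $t'$ at which it is not in the cylinder.
At this time $|\zeta'-p'|=2r$, or $\zeta_1=p_1$, or $\zeta_1=q_1$. We estimate the mass of each class.

(i) If $|\zeta'-p'|=2r$ at time $t'$, then
  $$\int_J{\bf1}_{Q(p,Mr)}(\zeta)\,|b'(\zeta)-b'(p)|\,d t\geq r.$$
By Chebyshev's inequality, these curves have mass at most
  $$\frac wr(2w)^d\int_Jg_r(p)\,d t\leq4Mc_0(2w)^d.$$

(ii) If $\zeta_1=p_1$ at time $t'$, then $|\zeta_1-p_1|$ passes from $0$ to a positive value between
$t'$ and $t^\ast$, while $\zeta$ stays in the cylinder. Hence, for all large $n$,
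  $$\frac1{\alpha_n}\int_J{\bf1}_U(\zeta)\,{\bf1}_{H_{\alpha_n}}(\zeta-p)\,
  |b^1(\zeta)-b^1(p)|\,d t\geq1.$$
The integral of the left hand side with respect to $\eta(d\zeta)$ is at most
$(2w)^d\int_J\tilde g_r^{\alpha_n}(p)\,d t$. By Fatou's lemma and \eqref{trace}, these curves lie in
a set of mass at most $2c_0(2w)^d$.

(iii) If $\zeta_1=q_1$ at time $t'$, the same argument applies with $q$ in place of $p$, because
\eqref{transversal} gives $|\zeta'-q'|\leq4r\leq w$ in the cylinder.

Adding these bounds, we obtain
  $$\eta(Z)\leq4^{d-1}r^d+(4M+4)c_0(4Mr)^d=(4^{d-1}+1)r^d,$$
which contradicts \eqref{mass}.
\end{proof}

For the rest of this section we fix $R>0$ and a compact set $E\subset\Gamma$ of integral curves
such that
  \begin{equation}\label{setting}
  Q(\gamma(t),2R)\subset U,\qquad|\gamma(t)-\gamma(s)|\leq\frac R{2L_0}\qquad
  \mbox{for all }\gamma\in E,\ s,t\in I.
  \end{equation}
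Let $0<\eps\leq R/L_0$ and $c>0$. We say that $\gamma\in E$ is \emph{calm} on a compact interval
$J\subset I$ if
  \begin{gather}
  \int_Jf_\eps(t,\gamma(t))\,d t\leq c,\label{calm-1}\\
  \int_J\mu_t\big(Q(\gamma(t),r)\big)\,d t\leq c\,(2r)^d\quad\mbox{for all }r\in[\eps,R].
  \label{calm-2}
  \end{gather}
The second condition bounds a truncated form of \eqref{maximal}, and the first one accounts for the
scales below $\eps$. We write $r_j=2^j\eps$ for $j\geq0$.

\begin{lemma}[Estimate at all scales]\label{lem-all}
There is a constant $c>0$, depending only on $d$ in Case I and only on $d$ and $\kappa$ in Case II,
with the following property. For every $\eps\in(0,R/L_0]$ there is an $\eta$-null set $N$ such that,
if $\gamma,\xi\in E\setminus N$ are both calm on $J$, then
  \begin{equation}\label{eps-bundle}
  |\gamma(t)-\xi(t)|\leq L_0\big(|\gamma(s)-\xi(s)|+\eps\big)\quad\mbox{for all }s,t\in J.
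  \end{equation}
\end{lemma}

\begin{proof}
Fix $s\in J$ and put $D=|\gamma(s)-\xi(s)|+\eps$. If $L_0D>R$, then \eqref{setting} gives
$|\gamma-\xi|\leq D+R/L_0\leq2D$ on $I$. We may therefore assume that $L_0D\leq R$.

\emph{Case I.} We take $N=\emptyset$. Let $\bar b_r(t,z)$ be the average of $b_t$ over $Q(z,r)$.
By \eqref{calm-1}, $\int_J|b(\gamma)-\bar b_\eps(\gamma)|\,d t\leq c\eps$. If
$\eps\leq r\leq r^\ast\leq\min\{3r,R\}$, then Lemma \ref{lem-BV}(ii) and \eqref{calm-2} give
  $$\int_J|\bar b_r(\gamma)-\bar b_{r^\ast}(\gamma)|\,d t\leq C_d\,cr.$$
We sum this over the radii $r_j\leq D$, ending with the radius $D$. The series is geometric, so
  $$\int_J|b(\gamma)-\bar b_D(\gamma)|\,d t\leq C_d\,cD.$$
The same bound holds for $\xi$.

Let $J'$ be the largest subinterval of $J$ containing $s$ on which $|\gamma-\xi|\leq2D$. On $J'$,
both $Q(\gamma,D)$ and $Q(\xi,D)$ lie in $Q(\gamma,3D)$. Lemma \ref{lem-BV}(ii) and \eqref{calm-2}
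then give $\int_{J'}|\bar b_D(\gamma)-\bar b_D(\xi)|\,d t\leq C_d\,cD$. Consequently,
  $$\sup_{J'}|\gamma-\xi|\leq D+\int_{J'}|b(\gamma)-b(\xi)|\,d t\leq(1+3C_d\,c)D.$$
If $3C_d\,c<1$, the right hand side is less than $2D$, and so $J'=J$.

\emph{Case II.} We take $N=\bigcup_{j\geq0}N_{r_j}$ and $c=\frac14\kappa c_0(12M)^{-d}$. The averages
of $b$ are now replaced by auxiliary curves. Choose $k$ with $2D\leq r_k<4D$. We claim that there are
curves $p_0,\ldots,p_k\in\Gamma\setminus N$ such that
  \begin{equation}\label{chain}
  \int_Jf_{r_j}(t,p_j(t))\,d t\leq c_0,\qquad|p_j(s)-\gamma(s)|\leq\frac{r_j}4,\qquad
  \sup_J|p_j-\gamma|\leq Mr_j.
  \end{equation}
The last inequality implies $Q(p_j(t),Mr_j)\subset Q(\gamma(t),8MD)\subset U$ for $t\in J$.

By \eqref{calm-1} we can take $p_0=\gamma$. Suppose that $p_j$ has been found for some $j<k$, and
write $r=r_j$. Then $\eps\leq6Mr\leq L_0D\leq R$. For $\zeta\in\Gamma$ define
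  $$\Phi(\zeta)=\int_J{\bf1}_{Q(\gamma(t),2Mr)}(\zeta(t))\,(f_r+f_{2r})(t,\zeta(t))\,d t.$$
From \eqref{f-mu} and \eqref{calm-2} we get
  $$\int_\Gamma\Phi\,d\eta\leq2\int_J\mu_t\big(Q(\gamma(t),6Mr)\big)\,d t
  \leq2c(12Mr)^d=\frac12c_0\kappa r^d.$$
The curves with $|\zeta(s)-\gamma(s)|\leq r/2$ have mass at least $\kappa r^d$. Hence one of them
satisfies $\zeta\notin N$ and $\Phi(\zeta)\leq c_0$. For this curve $|\zeta(s)-p_j(s)|\leq r$.

Let $J'$ be the largest subinterval of $J$ containing $s$ on which $|\zeta-p_j|\leq Mr$. On $J'$ we
have $\zeta\in Q(\gamma,2Mr)$, so that $\int_{J'}f_r(t,\zeta(t))\,d t\leq c_0$. Lemma \ref{lem-one}
shows that $|\zeta-p_j|<Mr$ on $J'$, whence $J'=J$. It follows that $\sup_J|\zeta-\gamma|\leq2Mr$
and $\int_Jf_{2r}(t,\zeta(t))\,d t\leq\Phi(\zeta)\leq c_0$. Thus $p_{j+1}=\zeta$ satisfies
\eqref{chain}, and the claim is proved.

Let $q_0,\ldots,q_k$ be the corresponding curves for $\xi$. Then
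$|p_k(s)-q_k(s)|\leq D+r_k/2\leq r_k$, and Lemma \ref{lem-one} gives $|p_k-q_k|<Mr_k$ on $J$.
Therefore $|\gamma-\xi|\leq3Mr_k\leq L_0D$ on $J$.
\end{proof}

From now on $c$ is the constant of Lemma \ref{lem-all}. The next result is the key estimate of the
paper.

\begin{proposition}[Weak type estimate]\label{prop-cover}
In either case, assume \eqref{setting}. Suppose that $\mu_t\leq h(t)\Leb^d+\nu_t$ on $U$ for
a.e.\ $t\in I$, where $h$ and $\nu_t$ are nonnegative and
  $$\int_Ih(t)\,d t\leq2^{-d-1}c.$$
Then there is a compact $L_0$-bundle $G\subset E$ on $I$ such that
  $$\eta(E\setminus G)\leq C_0\int_I\nu_t(U)\,d t,\qquad
  \mbox{where }C_0=\frac{2+2^{d+1}(3L_0)^d}c.$$
\end{proposition}

\begin{proof}
Let $\nu$ be the measure $\nu_t\,d t$ on $I\times U$. We may assume that its total mass $\|\nu\|$ is
finite. Fix $\eps\in(0,R/L_0]$, and let $N$ be the null set of Lemma \ref{lem-all}.

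First we discard the set $E_0$ of curves in $E$ which violate \eqref{calm-1} on $I$. Put
  $$S_t=\{\gamma(t):\gamma\in E\}\cap\{f_\eps(t,\cdot)>h(t)\}.$$
By \eqref{setting}, $S_t+y\subset U$ whenever $|y|\leq L_0\eps$. Hence \eqref{f-mu} gives
$\int_{S_t}(f_\eps-h)\,d z\leq\nu_t(U)$ for a.e.\ $t$. Along each curve of $E_0$, the integral of
$(f_\eps-h)^+$ over $I$ is at least $c/2$. Therefore
  \begin{equation}\label{E0}
  \eta(E_0)\leq\frac2c\|\nu\|.
  \end{equation}

For $\gamma\in E\setminus(E_0\cup N)$, consider the continuous function
  $$t\mapsto\max_{j:\,r_j\leq2R}\ (2r_j)^{-d}\int_{t_0}^t\mu_s\big(Q(\gamma(s),r_j)\big)\,d s,
  \quad t\in I.$$
Let $E_1$ be the set of those curves for which it reaches the value $2^{-d}c$. For $\gamma\in E_1$,
let $\tau(\gamma)$ be the first time at which this happens, and let $r(\gamma)$ be a radius attaining
the maximum at that time. Every $r\in[\eps,R]$ satisfies $r\leq r_j<2r$ for some $j$. Hence each
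$\gamma\in E_1$ is calm on $[t_0,\tau(\gamma)]$, and each curve of $E\setminus(E_0\cup E_1\cup N)$ is
calm on $I$.

To $\gamma\in E_1$ we attach the stopped tube
  $$\mathcal T_\gamma=\big\{(t,z):t_0\leq t\leq\tau(\gamma),\ |z-\gamma(t)|\leq r(\gamma)\big\}
  \subset I\times U.$$
The definition of $\tau(\gamma)$ and the bound on $h$ give
  \begin{equation}\label{tube}
  \nu(\mathcal T_\gamma)\geq2^{-d-1}c\,(2r(\gamma))^d.
  \end{equation}
Suppose that $\mathcal T_\gamma$ and $\mathcal T_\xi$ meet at time $s$, and that
$r(\xi)\leq r(\gamma)$. Then $|\gamma(s)-\xi(s)|\leq2r(\gamma)$, and both curves are calm on
$[t_0,s]$. By \eqref{eps-bundle},
  \begin{equation}\label{engulf}
  |\gamma(t_0)-\xi(t_0)|\leq3L_0\,r(\gamma).
  \end{equation}

We now choose $\gamma_1,\gamma_2,\ldots\in E_1$ successively. At each step we take a tube of largest
radius among those disjoint from the tubes already chosen. By \eqref{tube} and $r(\gamma)\geq\eps$,
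the procedure ends after finitely many steps. Every tube then meets a chosen tube of at least the
same radius. By \eqref{engulf}, at time $t_0$ every curve of $E_1$ lies in one of the sets
$U\cap Q(\gamma_i(t_0),3L_0r(\gamma_i))$. Since $\rho_{t_0}\leq1$ on $U$ and the chosen tubes are
disjoint, \eqref{tube} yields
  \begin{equation}\label{E1}
  \eta(E_1)\leq(3L_0)^d\sum_i(2r(\gamma_i))^d\leq\frac{2^{d+1}(3L_0)^d}c\|\nu\|.
  \end{equation}

Let $G_\eps$ be the closure of $E\setminus(E_0\cup E_1\cup N)$. Its curves satisfy
\eqref{eps-bundle} with $J=I$, and $\eta(E\setminus G_\eps)\leq C_0\|\nu\|$ by \eqref{E0} and
\eqref{E1}. Lemma \ref{lem-limit} completes the proof.
\end{proof}

\section{Proof of the main results}

We first prove the statement for measures on the path space, and then return to the flow $X_t$.

\begin{proposition}[Lusin--Lipschitz property of regular measures]\label{prop-main}
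Let $b\in L^1(0,T;BV_{loc})$ and let $\eta$ be regular for $b$. Assume either that $b$ satisfies
{\rm(A)}, or that $1/\rho_t$ is locally bounded, uniformly in $t$. Then for every compact set
$E\subset\Gamma$ of integral curves and every $\delta>0$, there are $L<\infty$ and a compact
$L$-bundle $G\subset E$ on $[0,T]$ with $\eta(E\setminus G)\leq\delta$.
\end{proposition}

\begin{proof}
Let $V$ be a bounded open set containing $Q(\gamma(t),8)$ for all $\gamma\in E$ and $t\in[0,T]$.
After multiplying $\eta$ by a constant, we may assume that $\rho_t\leq1$ on $V$. Under (A) we shall
use Case I of Section 3. Otherwise $\rho_t\geq\kappa$ on $V$ for some $\kappa>0$, and we shall use
Case II. This fixes the constants $c$, $L_0$ and $C_0$. Let $\Lambda\geq1$ be a large number, to be
chosen at the end.

\emph{Step 1: a linear change of variables.} For a matrix $H$, let $[H]$ denote $\|H\|$ in Case I and
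$\|H\|-|H_{11}|$ in Case II. Let $P_0$ be a matrix of rank one with $\|P_0\|=1$, which in Case I has
trace zero. Choose an orthogonal matrix $O$ such that only the first column of $OP_0O^{-1}$ is
nonzero. This column has Euclidean length at most $1$, and its first entry is $\textup{tr}\,P_0$.
Put
  $$A=\Lambda^{-1/d}\,\textup{diag}(\Lambda,1,\ldots,1)\,O.$$
Conjugation by the diagonal matrix divides the other entries of that column by $\Lambda$. Hence
$[AP_0A^{-1}]\leq d/\Lambda$. Moreover, for all vectors $y$ and matrices $H$,
  \begin{equation}\label{A-1}
  |\det A|=1,\qquad|A^{\pm1}y|\leq d\Lambda|y|,\qquad\|AHA^{-1}\|\leq d\Lambda\|H\|.
  \end{equation}
It follows that
  \begin{equation}\label{A-2}
  [AHA^{-1}]\leq\frac{2d}\Lambda\quad\mbox{whenever }\|H-P_0\|\leq\Lambda^{-2}.
  \end{equation}

The image of $\eta$ under $\gamma\mapsto A\gamma$ is regular for the field
$b^A(t,y)=Ab(t,A^{-1}y)$, and $Db^A_t=A_\#\big(A\,Db_t\,A^{-1}\big)$. Since $|\det A|=1$, the new
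densities satisfy on $AV$ the same bounds as the old ones on $V$. Thus Proposition \ref{prop-cover}
applies in the new variables with the same constants $c$, $L_0$ and $C_0$.

\emph{Step 2: localization.} Choose $\lambda>0$ such that
  $$\int_0^T\!\!\int_V(\|\nabla b_t\|-\lambda)^+\,d z\,d t\leq\Lambda^{-2}.$$
By Lusin's theorem and Theorem \ref{thm-alberti}, there is a compact set $F\subset[0,T]\times V$ with
$\beta(([0,T]\times V)\setminus F)\leq\Lambda^{-2}$, on which $P$ is continuous and has rank one. In
Case I we also require that $\textup{tr}\,P=0$ on $F$. Define measures on $V$ by
  $$\theta_t=d\Lambda\,(\|\nabla b_t\|-\lambda)^+\Leb^d
  +\Big(\frac{2d}\Lambda+d\Lambda\,{\bf1}_{F^c}(t,\cdot)\Big)|D^sb_t|.$$
Then
  \begin{equation}\label{small}
  \int_0^T\theta_t(V)\,d t\leq\frac{2d}\Lambda\big(1+\beta([0,T]\times V)\big).
  \end{equation}

Choose $\ell\in(0,1]$ so that the oscillation of $P$ on $F\cap(I\times Q(z,4\ell))$ is at most
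$\Lambda^{-2}$, for every $z$ and every interval $I$ of length at most $\ell$. Put
$R=\ell/(2d\Lambda)$. Since $E$ is equicontinuous, we can divide $[0,T]$ into $n$ consecutive
compact intervals $I$ such that
  \begin{equation}\label{partition}
  |I|\leq\ell,\qquad d\Lambda\lambda|I|\leq2^{-d-1}c,\qquad
  \sup_{\gamma\in E}\,\sup_{s,t\in I}|\gamma(t)-\gamma(s)|\leq\frac R{2d\Lambda L_0}\leq\ell.
  \end{equation}

For such an interval $I$ and for $z\in\ell\Z^d$, consider the compact set
  $$E_{I,z}=\{\gamma\in E:\gamma(I)\subset Q(z,3\ell)\}.$$
We only keep the pairs $(I,z)$ for which it is nonempty; for these, $Q(z,4\ell)\subset V$. If $F$
meets $I\times Q(z,4\ell)$, let $A$ be the matrix of Step 1, where $P_0$ is the value of $P$ at some
point of the intersection. Otherwise let $A$ be the identity. Put $U=AQ(z,4\ell)$. By \eqref{A-1} and
\eqref{A-2}, the measures $\mu_t$ associated to $b^A$ satisfy
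  $$\mu_t\leq d\Lambda\lambda\,\Leb^d+A_\#\theta_t\quad\mbox{on }U,\mbox{ for a.e. }t\in I.$$
By \eqref{A-1} and \eqref{partition}, the curves $A\gamma$ with $\gamma\in E_{I,z}$ satisfy
\eqref{setting}. We apply Proposition \ref{prop-cover} and return to the original variables. This
gives a compact set $G_{I,z}\subset E_{I,z}$ which is an $L_1$-bundle on $I$, where
$L_1=(d\Lambda)^2L_0$, and
  \begin{equation}\label{local-loss}
  \eta(E_{I,z}\setminus G_{I,z})\leq C_0\int_I\theta_t\big(Q(z,4\ell)\big)\,d t.
  \end{equation}

\emph{Step 3: gluing.} Let
  $$G'=E\setminus\bigcup_{I,z}(E_{I,z}\setminus G_{I,z}).$$
Each point belongs to at most $9^d$ of the cubes $Q(z,4\ell)$. By \eqref{small} and
\eqref{local-loss},
  $$\eta(E\setminus G')\leq\frac{2d\,9^dC_0}\Lambda\big(1+\beta([0,T]\times V)\big).$$
As $C_0$ does not depend on $\Lambda$, the right hand side is at most $\delta$ when $\Lambda$ is large.

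Let $\gamma,\xi\in G'$, and let $s,t$ belong to the same interval $I$. If
$|\gamma(s)-\xi(s)|\leq\ell$, choose $z\in\ell\Z^d$ with $|\gamma(s)-z|\leq\ell$. By
\eqref{partition} both curves lie in $E_{I,z}$, and hence in $G_{I,z}$. If
$|\gamma(s)-\xi(s)|>\ell$, then \eqref{partition} gives $|\gamma(t)-\xi(t)|\leq3|\gamma(s)-\xi(s)|$.
Since $L_1\geq3$, the set $G'$ is an $L_1$-bundle on each interval $I$. Its closure is therefore a
compact $L_1^n$-bundle on $[0,T]$.
\end{proof}

We can now prove the results announced in the introduction.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix a sample point for which the conclusions of Proposition \ref{prop-transform} hold. By Lusin's
theorem there is a compact set $\Sigma_0\subset B$ with $\Leb^d(B\setminus\Sigma_0)\leq\delta/2$, on
which $x\mapsto Y_\cdot(x)$ is continuous and $Y_\cdot(x)$ is an integral curve of $\tilde b$
starting from $x$. Apply Proposition \ref{prop-main} to the compact set
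$E=\{Y_\cdot(x):x\in\Sigma_0\}$, with $\delta/2$ in place of $\delta$, and put
  $$\Sigma=\{x\in\Sigma_0:Y_\cdot(x)\in G\}.$$
Then $\Sigma$ is compact and $\Leb^d(\Sigma_0\setminus\Sigma)\leq\eta(E\setminus G)\leq\delta/2$.
The bundle inequality for the pairs of times $(0,t)$ and $(t,0)$ gives \eqref{bilip} for $Y_t$.
Finally, $X_t=\phi_t\circ Y_t$, and the maps $\phi_t$ are bi-Lipschitz on bounded sets, uniformly in
$t\in[0,T]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Sigma_n$ be given by Theorem \ref{thm-main} for the ball $B(0,n)$ and $\delta=2^{-n}$. The
compact sets $\bigcap_{k\geq n}\Sigma_k$ increase to a set $\Sigma_\infty$ of full measure. On each
of them $X_t$ is bi-Lipschitz, so $X_t$ is injective on $\Sigma_\infty$. On each of them $X_t$ also
agrees with a Lipschitz map of $\R^d$. By the theorems of Rademacher and Lebesgue, $X_t$ is
approximately differentiable almost everywhere. For a Borel set $S\subset\Sigma_\infty$, injectivity
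and the area formula give
  $$\Leb^d(S)=\int_{X_t(S)}K_t(y)\,d y=\int_SK_t(X_t(x))\,|\det\nabla X_t(x)|\,d x.$$
Since $S$ is arbitrary, the last integrand equals $1$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quant}]
Here $\phi_t(x)=x+\sigma W_t$. Thus $\tilde b$ satisfies the same hypothesis as $b$, with translated
measures $\nu_t$, and the densities of $\eta/\Theta$ are bounded by $1$. Choose $\Sigma_0$ and $E$ as
in the proof of Theorem \ref{thm-main}. Take $R$, and then a cube $U$, so large that \eqref{setting}
holds on $[0,T]$ with $L_0=3$. Divide $[0,T]$ into
  $$n\leq1+\frac{2^{d+1}}c\int_0^Th(t)\,d t$$
intervals, on each of which the integral of $h$ is at most $2^{-d-1}c$. On each interval apply Case I
of Proposition \ref{prop-cover} to $\eta/\Theta$. The intersection $G$ of the resulting sets is a
compact $3^n$-bundle on $[0,T]$, and
  $$\eta(E\setminus G)\leq C_0\,\Theta\int_0^T\nu_t(\R^d)\,d t.$$
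The constants $c$ and $C_0$ depend only on $d$, and $X_t(x)-X_t(y)=Y_t(x)-Y_t(y)$. We conclude by
defining $\Sigma$ as before.
\end{proof}

We close with a remark on uniqueness. Let $X$ be as in Theorem \ref{thm-main}, and let $\bar X$ be any
other generalized flow, with corresponding measures $\eta$ and $\bar\eta$. Then $\eta+\bar\eta$
satisfies the assumptions of Proposition \ref{prop-main}. Two curves of a bundle which start from the
same point coincide. Hence, almost surely, $X_\cdot(x)=\bar X_\cdot(x)$ for a.e.\ $x$. For
$\sigma\equiv0$ this recovers the uniqueness of the flow proved in \cite{A04} and \cite{BB20}.

\end{document}
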